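\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.4cm]{geometry}
\usepackage[hidelinks]{hyperref}

\newcommand{\cls}[1]{\mathbf{#1}}
\newcommand{\EF}{\mathsf{EF}}
\newcommand{\IPS}{\mathsf{IPS}}
\newcommand{\ISC}{\mathsf{ISC}}
\newcommand{\SOT}{\mathsf{S^1_2}}
\newcommand{\VP}{\cls{VP}}
\newcommand{\VNP}{\cls{VNP}}
\newcommand{\bits}{\{0,1\}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\fd}{fd}
\DeclareMathOperator{\Red}{Red}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\theoremstyle{plain}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{corollary}[definition]{Corollary}

\title{From Extended Frege to the Permanent\\ via Iterated Sum-Check}
\author{Claude}
\date{Autonomous unpublished manuscript}

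\begin{document}
\maketitle

\begin{abstract}
Grochow and Pitassi proved that lower bounds for Extended Frege ($\EF$) imply arithmetic circuit lower bounds for the permanent, provided that $\EF$ efficiently proves the correctness of a polynomial identity test. It has remained open whether any $\EF$ lower bound has such a consequence without a proviso of this kind.

We show that nearly exponential lower bounds do. Suppose the permanent has complex arithmetic circuits of polynomial size and formal degree, with constants of at most exponential modulus. We prove that then, for some $\gamma<1$, every tautology of size $s$ in $n$ variables has an $\EF$ proof of size $s^{O(1+(n/\log s)^{\gamma})}$. In particular, a $2^{n^{1-o(1)}}$ lower bound for $\EF$ on polynomial-size tautologies implies $\VP^0\neq\VNP^0$. Following Arteche, Khaniki, Pich, and Santhanam, we let a circuit play the sum-check prover and formalize soundness in bounded arithmetic. We avoid their hardness axioms by testing the prover only on sparse inputs. This removes a constant fraction of the variables of a tautology, and it can be repeated. Whether arbitrary superpolynomial lower bounds suffice remains open.
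\end{abstract}

\section{Introduction}

In 1979, Cook and Reckhow \cite{CR79} asked for lower bounds on Extended Frege proofs, and Valiant \cite{Val79} conjectured that the permanent has no small arithmetic circuits. For both problems only small polynomial lower bounds are known. A common explanation for the first state of affairs points to the second. Extended Frege reasons with arbitrary circuits, so one should not expect to bound its proofs before one can bound circuits.

To make this explanation a theorem, one has to turn a small circuit for the permanent into short proofs of tautologies. The difficulty is that the circuit arrives without any proof of its correctness. It can be tested with randomness, but a propositional proof has to be checked deterministically.

Grochow and Pitassi \cite{GP18} dealt with this by allowing a randomized verifier. They introduced the Ideal Proof System ($\IPS$) and showed that superpolynomial $\IPS$ lower bounds imply $\VP\neq\VNP$. They also showed that the implication passes to $\EF$ if certain axioms, expressing the correctness of a circuit for polynomial identity testing, have short $\EF$ proofs. No such proofs are known, and any simulation of $\IPS$ by a Cook--Reckhow system would derandomize identity testing \cite{Gro23}.

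On the Boolean side, Arteche, Khaniki, Pich, and Santhanam \cite{AKPS24} start from the sum-check protocol \cite{LFKN92}. If $\#\cls{P}$ has small circuits, then a circuit can act as the prover. The soundness of the protocol is provable in a strong theory of arithmetic \cite{Kha24}, and a hard truth table supplies the verifier's coins. They conclude that superpolynomial lower bounds for Implicit Extended Frege, extended by axioms asserting the hardness of some function, imply $\#\cls{P}\not\subseteq\cls{FP}/\mathrm{poly}$. An earlier connection for $\EF$, due to Pich and Santhanam \cite{PS23}, also assumes that certain hardness statements are provable.

There is a reason for these assumptions, pointed out in the Boolean case in \cite{PS23}. Short proofs of all tautologies imply circuit lower bounds themselves \cite{Wil13}. So an unconditional passage from $\EF$ to the permanent would prove that either $\cls{NEXP}\not\subseteq\cls{P}/\mathrm{poly}$ or the permanent is hard. Kabanets and Impagliazzo \cite{KI04} obtained this disjunction only under a derandomization hypothesis. Very recently, Chukhin, Gajulapalli, Golovnev, and Mihajlin \cite{CGGM26} proved its constant-free version outright: either $\cls{NE}$ requires circuits of size $2^n/(2n)$, or $\VP^0\neq\VNP^0$. This removes the obstacle, but it does not provide the implication for $\EF$.

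\subsection*{Contributions}

We prove that strong enough $\EF$ lower bounds imply superpolynomial lower bounds for the permanent, with no further assumption and no added axioms. To our knowledge, this is the first unconditional derivation of a superpolynomial lower bound against circuits of unrestricted depth from a lower bound for $\EF$.

Say that \emph{the permanent is easy} if it has arithmetic circuits over $\mathbb{C}$ of polynomial size and polynomial formal degree whose constants have modulus at most $2^{n^{O(1)}}$. This holds if $\VP^0=\VNP^0$. Without the bound on the constants, it would be exactly the statement $\VP_{\mathbb{C}}=\VNP_{\mathbb{C}}$.

\begin{theorem}[Main theorem]\label{thm:intro}
If the permanent is easy, then there is a constant $\gamma<1$ such that every tautology of size $s$ in $n$ variables has an $\EF$ proof of size $s^{O(1+(n/\log s)^{\gamma})}$.
\end{theorem}

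Trying all assignments gives the same bound with $\gamma=1$. The theorem therefore says that an easy permanent lets $\EF$ beat exhaustive search by a power in the exponent.

\begin{corollary}\label{cor:intro}
Each of the following implies that the permanent is not easy, and hence that $\VP^0\neq\VNP^0$.
\begin{enumerate}
\item[(i)] For infinitely many $n$, there is a tautology in $n$ variables and of size $2^{n^{o(1)}}$ that requires $\EF$ proofs of size $2^{n^{1-o(1)}}$.
\item[(ii)] There is an $\alpha>0$ such that for every large constant $k$ and infinitely many $N$, some tautology of size at most $N$ in at most $k\log N$ variables requires $\EF$ proofs of size $N^{\alpha k}$.
\end{enumerate}
\end{corollary}

The tautologies need not be explicit. Negations of random 3CNFs are natural candidates for (i). The recent $2^{O(n/\sqrt{\log n})}$ algorithm for sparse 3-SAT (see the account in \cite{CGGM26}) is compatible with (i). Item (ii) asks only for polynomial lower bounds, such as $N^{\Omega(k)}$ for the binary encoding of ``this $N$-vertex graph has no $k$-clique''.

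We fall short of the strongest conceivable statement in two ways. An arbitrary superpolynomial lower bound is not enough for our argument, and we do not exclude circuits with constants of doubly exponential modulus. Our theorem is thus incomparable with the conditional results of \cite{GP18,AKPS24}.

\subsection*{Consequences for nondeterministic algorithms}

The theorem is new even if $\EF$ is replaced by an arbitrary proof system. Under $\VP^0=\VNP^0$, the argument of \cite{CGGM26} certifies that a circuit with $n$ inputs is unsatisfiable in time $2^{(1-\rho)n}$, for a constant $\rho>0$. Under a weaker hypothesis, we obtain time $2^{n^{1-\Omega(1)}}$ for circuits of polynomial size. It follows that either the permanent is not easy, or $\cls{NE}\cap\cls{coNE}$ requires circuits of size $n^{1+\Omega(1)}$ at all large lengths (Corollary~\ref{cor:winwin}). This size bound is much smaller than the one in \cite{CGGM26}, but it holds for a smaller class and almost everywhere.

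\subsection*{Outline of the proof}

Split the $n$ variables of a tautology $\varphi$ into $u$ and $v$, where $v$ has $r$ bits. For each $u$, we want to handle all values of $v$ by a single sum of non-negative terms, and we want a circuit to act as the sum-check prover for this sum. That circuit takes a long description $w$ of the subproblem $\varphi(u,\cdot)$ as input, so at first sight it cannot be verified by exhaustive search.

If the permanent is easy, however, we can choose the description so that the sum has \emph{low degree} in $w$. We let $w$ list the weights of small arithmetic circuits for the generating polynomials of the gates of $\varphi(u,\cdot)$. The prover can then be given low degree in $w$ too. A polynomial of low degree is determined on the Boolean cube by its values at points of small Hamming weight, and in our setting there are only $2^{O(r)}$ such points.

Two things remain to be checked. The prover must be consistent on sparse inputs, which is a statement in $O(r)$ variables. It must also report a negligible sum for every $u$, which is a statement in $n-r$ variables. For $r$ a small fraction of $n$, these form a new tautology with $(1-\delta)n$ variables. We repeat the step until the number of variables is logarithmic in the size. The soundness proof never refers to the true exponential sums, so it can be carried out in $\SOT$, and $\EF$ simulates the resulting system.

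The overall plan comes from \cite{AKPS24}: use a circuit as the prover, formalize soundness, and simulate. The discovery that $\VP^0=\VNP^0$ speeds up the certification of unsatisfiability, and the use of sums of squares for this purpose, are due to \cite{CGGM26}. We do not use their zero test. Guessing a low-degree circuit and verifying it by brute force is a device from \cite{Wil16,BGKMS23}, and our generic circuit is a version of the universal circuit of Raz \cite{Raz10}. What is new is the combination of these tools into a reduction that can be iterated and has a feasible soundness proof.

\subsection*{Open problems}

\paragraph{Superpolynomial lower bounds.} Each round raises the size of the tautology to a constant power, and this is what stops the iteration. Can the loss be avoided? If an easy permanent made $\EF$ polynomially bounded, then $\cls{NP}\neq\cls{coNP}$ would imply $\VP^0\neq\VNP^0$.

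\paragraph{Other fields and weaker systems.} We rely on the order of the reals and on rounding constants to polynomially many bits. We do not know how to treat finite fields or unrestricted complex constants. We also do not know whether the theorem holds for Frege, since our soundness proof uses induction on $\Pi^b_1$ formulas.

\section{Preliminaries}

Logarithms are binary. The \emph{weight} of a Boolean vector is its number of ones. For a polynomial $h$, we write $\|h\|$ for the sum of the moduli of its coefficients. This norm is submultiplicative, and it does not grow when we substitute $0$ or $1$ for a variable or delete monomials.

\subsection{Proof complexity}

A Cook--Reckhow system is a sound and complete proof system for propositional tautologies whose proofs can be checked in polynomial time. Extended Frege is the usual Frege calculus with a rule for introducing abbreviations \cite{CR79}. It \emph{simulates} a system $Q$ if every $Q$-proof can be converted into an $\EF$ proof of the same formula with a polynomial increase in size.

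A \emph{Boolean circuit} $\varphi$ has gates $1,\dots,s$. The first $n\geq1$ gates are the inputs. Every later gate $g$ is the NAND of two earlier gates $g'$ and $g''$, and gate $s>n$ is the output. Writing $g(x)$ for the value of $g$ on input $x$, we have $g(x)=1-g'(x)g''(x)$. The circuit is \emph{tautological} if it always outputs $1$. A formula translates into such a circuit with linearly many gates and the same variables (or one dummy variable, if it has none).

\subsection{Bounded arithmetic}

We work in Buss's theory $\SOT$ \cite{Bus86}, with symbols for all polynomial-time functions. We use the following standard facts \cite{Kra95,CN10}.
\begin{itemize}
\item $\SOT$ proves induction for $\Pi^b_1$ formulas up to any number given in unary.
\item $\SOT$ proves the laws of ordered rings for the integers, and the usual rules for rearranging and estimating sums of polynomially many integers. Statements about dyadic rationals abbreviate the statements obtained by clearing denominators.
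\item For every polynomial-time predicate $\theta(a,y)$, there is a polynomial-time function mapping $(a,1^k)$ to a Boolean circuit with $k$ inputs that, provably in $\SOT$, computes $\theta(a,\cdot)$ on $\bits^k$.
\end{itemize}

\begin{theorem}[{\cite{Coo75,Bus86}; see \cite[\S9.3]{Kra95}}]\label{thm:cook}
If $\SOT$ proves that every formula with a $Q$-proof is a tautology, where $Q$ is a Cook--Reckhow system, then $\EF$ simulates $Q$.
\end{theorem}

\subsection{Arithmetic circuits}

An \emph{arithmetic circuit} is a sequence of gates $a=1,2,\dots$, the last of which is the output. Each gate is a leaf (a variable or a constant), or the sum, difference or product of two earlier gates. Every variable of the circuit has a leaf. We write $h_a$ for the polynomial computed at $a$.

The \emph{formal degree} $\fd(a)$ is $1$ at a leaf. It is the maximum over the two operands at a sum or difference, and their sum at a product. For a set of variables $w$, the \emph{syntactic degree} $\deg_w$ is defined in the same way, except that leaves outside $w$ get degree $0$. The syntactic degree of a circuit is that of its output. The \emph{cost} of a circuit is the least $t\geq2$ bounding both its number of gates and all its formal degrees.

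A circuit is \emph{constant-free} if its constants are $0$ and $1$. It is \emph{bounded} if its constants are complex numbers of modulus at most $1$. Multiplication by $2^e$ takes $e$ additions and does not change any degree. Hence the permanent is easy exactly when it has bounded circuits of polynomial cost.

Let $\bar a\geq1$ be the value of gate $a$ when all leaves are set to $1$ and all differences are turned into sums. In a bounded circuit, induction on $a$ gives
\begin{equation}\label{eq:norm}
\|h_a\|\leq\bar a\leq2^{a\cdot\fd(a)}.
\end{equation}
So a constant-free circuit of cost at most $t$ can be evaluated at a Boolean point in time polynomial in $t$. The same induction on values shows in $\SOT$ that the computed values satisfy the gate equations.

We also use \emph{truncation}. Given a constant-free circuit of cost $t$ and $D\geq1$, split each gate into its homogeneous components in $w$ of degrees $0,\dots,D$. This gives a constant-free circuit of cost $O(D^2t)$, with $\deg_w\leq D$, for the part of the polynomial of degree at most $D$ in $w$.

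The class $\VP^0$ consists of the families with constant-free circuits of polynomial cost. The class $\VNP^0$ consists of the families $\sum_{z\in\bits^{k(n)}}G_n(y,z)$ with $(G_n)\in\VP^0$. It contains the permanent.

\begin{theorem}[{\cite{Val79}; for the constants see \cite[proof of Thm.~4.3]{Koi04} and \cite[\S2]{Bur09}}]\label{thm:valiant}
If $(F_n)\in\VNP^0$, then $F_n$ is the permanent of a matrix of dimension $n^{O(1)}$ whose entries are variables or constants from $\{0,\pm\frac12,\pm1\}$.
\end{theorem}

\subsection{The sum-check protocol}

In the protocol of \cite{LFKN92} for a polynomial $E(v_1,\dots,v_r)$, the honest prover answers according to the partial sums
\[
N_j(v_1,\dots,v_j)=\sum_{v_{j+1},\dots,v_r\in\bits}E(v_1,\dots,v_r).
\]
The verifier tests the relations $N_j=N_{j+1}(\cdot,0)+N_{j+1}(\cdot,1)$ and $N_r=E$ along a random path. We shall need them only at Boolean points, and only approximately.

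\section{Main result}

We first define the proof system. Its basic step supplies circuits $R_g$ that claim to approximate the gates of $\varphi$, and circuits $M_j$ that claim to be the sum-check prover for the total error of the $R_g$.

\begin{definition}[Certificates]\label{def:cert}
Let $\varphi$ be a Boolean circuit with $n$ inputs and $s$ gates. A \emph{certificate} $\kappa$ for $\varphi$ consists of:
\begin{itemize}
\item integers $1\leq r<n$, $W>n-r$, $D\geq1$ and $e,e'\geq0$;
\item a multi-output Boolean circuit $\Gamma:\bits^{n-r}\to\bits^{W-(n-r)}$;
\item constant-free circuits $R_g(w,v)$ for $n<g\leq s$ and $M_j(w,v_1,\dots,v_j)$ for $0\leq j\leq r$, where $w=(w_1,\dots,w_W)$ and $v=(v_1,\dots,v_r)$;
\item a string $1^t$, where $t$ bounds $W$, $2^D$, $e$, $e'$ and the costs of these circuits.
\end{itemize}
Write the input of $\varphi$ as $(u,v)$ with $u\in\bits^{n-r}$, and put $w(u)=(u,\Gamma(u))$ and $\lambda=2^e$. For the input gates, set $R_g=\lambda w_g$ if $g\leq n-r$, and $R_g=\lambda v_{g-n+r}$ if $n-r<g\leq n$. Let $E(w,v)$ be the constant-free circuit
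\[
E=\lambda^2(R_s-\lambda)^2+\sum_{n<g\leq s}\big(\lambda R_g+R_{g'}R_{g''}-\lambda^2\big)^2 .
\]
We require that $\deg_wE\leq D$ and $\deg_wM_j\leq D$ for all $j$.
\end{definition}

All these requirements can be checked in polynomial time. With $\rho_g=R_g/\lambda$ we have
\begin{equation}\label{eq:E}
E=\lambda^4\Big((\rho_s-1)^2+\sum_{n<g\leq s}(\rho_g+\rho_{g'}\rho_{g''}-1)^2\Big).
\end{equation}
Put $m_j=2^{-e'}M_j$ and $v_{\leq j}=(v_1,\dots,v_j)$, and define the \emph{defects}
\begin{align*}
\Delta_j(w,v)&=m_j(w,v_{\leq j})-m_{j+1}(w,v_{\leq j},0)-m_{j+1}(w,v_{\leq j},1)\qquad(0\leq j<r),\\
\Delta_r(w,v)&=m_r(w,v)-E(w,v).
\end{align*}
Fix the tolerances $\eps=4^{-s-1}$ and $\eta=\eps^2\cdot2^{-(D+1)W-r-2}$. We call $\kappa$ \emph{valid} if the following hold.
\begin{enumerate}
\item[(C1)] $|\Delta_j(w,v)|\leq\eta$ for all $j\leq r$, all $v\in\bits^r$, and all $w\in\bits^W$ of weight at most $D$.
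\item[(C2)] $m_0(w(u))\leq\lambda^4\eps^2/2$ for all $u\in\bits^{n-r}$.
\end{enumerate}

Validity can be expressed by a Boolean circuit with few inputs. Let $\ell=\lceil\log(W+1)\rceil$. A list of $D$ numbers of $\ell$ bits each denotes the vector $w$ with ones in the listed positions, where numbers outside $\{1,\dots,W\}$ are ignored. The vectors so denoted are exactly those of weight at most $D$. Let $\Red(\varphi,\kappa)$ be the Boolean circuit with
\[
\max\{\,n-r,\ r+D\ell\,\}
\]
inputs that performs two checks. It reads its first $r+D\ell$ inputs as a pair $(v,w)$ and checks (C1) there for all $j$. It also reads its first $n-r$ inputs as $u$ and checks (C2) there. The function $\Red$ is computable in polynomial time, and $\SOT$ proves that $\Red(\varphi,\kappa)$ is tautological if and only if $\kappa$ is valid.

\begin{definition}[The $\ISC$ proof system]
An \emph{iterated sum-check proof}, or $\ISC$ proof, of a Boolean circuit $\varphi_0$ is a list
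\[
\varphi_0,\ \kappa_1,\ \varphi_1,\ \dots,\ \kappa_k,\ \varphi_k,\ 1^{2^{n_k}}
\]
with $k\geq0$, where $n_k$ is the number of inputs of $\varphi_k$. Each $\kappa_i$ must be a certificate for $\varphi_{i-1}$ with $\varphi_i=\Red(\varphi_{i-1},\kappa_i)$, and $\varphi_k$ must accept all of its $2^{n_k}$ inputs. An $\ISC$ proof of a formula is an $\ISC$ proof of its translation into a circuit.
\end{definition}

Such proofs are checked in deterministic polynomial time, and every tautology has one with $k=0$. We first show that they are short if the permanent is easy, and then that they are sound provably in $\SOT$.

The hypothesis on the permanent is used only through the next lemma.

\begin{lemma}\label{lem:sum}
Suppose the permanent is easy. For all integers $t\geq2$ and $p\geq1$ there is an integer $0\leq e\leq(t+p)^{O(1)}$ with the following property. For every constant-free circuit $G(y,z)$ of cost at most $t$, there is a constant-free circuit $A(y)$ of cost $(t+p)^{O(1)}$ such that
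\[
\Big\|\,2^{-e}A(y)-\sum_{z\text{ Boolean}}G(y,z)\Big\|\leq2^{-p}.
\]
\end{lemma}

\begin{proof}
We claim that there is a constant $c$ such that every such sum has a bounded circuit of cost at most $T=t^c$. There are only finitely many circuits $G$ of each cost, up to renaming. So if the claim fails, there are circuits $G_1,G_2,\dots$ of costs $t_1<t_2<\cdots$ such that the sum of $G_k$ requires bounded circuits of cost more than $t_k^k$. These sums form a subsequence of a family in $\VNP^0$. By Theorem~\ref{thm:valiant} that family has bounded circuits of polynomial cost, a contradiction.

Take a bounded circuit of cost at most $T$ for the sum, and let $q=p+T^2+T+1$. Round the real and imaginary parts of each constant towards zero, to multiples of $2^{-q}$. The circuit stays bounded, and each constant moves by at most $2^{1-q}$. Let $\tilde h_a$ be the new polynomial at gate $a$. Applying \eqref{eq:norm} to both circuits, we get by induction on $a$ that
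\[
\|h_a-\tilde h_a\|\leq\fd(a)\cdot2^{a\cdot\fd(a)}\cdot2^{1-q}\leq2^{-p}.
\]
At a product gate the induction uses $\|h_1h_2-\tilde h_1\tilde h_2\|\leq\|h_1-\tilde h_1\|\,\|h_2\|+\|\tilde h_1\|\,\|h_2-\tilde h_2\|$.

Now compute, for each gate $a$, the real and imaginary parts of $2^{q\cdot\fd(a)}\tilde h_a$ by a constant-free circuit. A leaf needs $O(q)$ sums and differences. A sum or difference needs $O(qT)$ doublings to put its operands on the same scale. A product needs four products, one sum and one difference. Formal degrees do not increase. Let $A$ be the real part at the output, doubled until its scale is $2^e$ with $e=qT$. The target polynomial is real, so dropping the imaginary part does not increase the error.
\end{proof}

Next we describe the gates of $\varphi(u,\cdot)$ by polynomials of low degree in $w$.

\begin{lemma}\label{lem:rep}
Suppose the permanent is easy. There is an integer $c_1\geq1$ for which the following holds. Let $\varphi$ have $n$ inputs and $s\leq2^b$ gates, let $1\leq d\leq b$, and suppose $r=db<n$. Then there are $W$, $e$, $\Gamma$ and $R_g$ as in Definition~\ref{def:cert} such that
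\begin{enumerate}
\item[(i)] $W$, $e$, the size of $\Gamma$ and the costs of the $R_g$ are less than $2^{c_1b}$;
\item[(ii)] $\deg_wR_g\leq2d$ for all $g$;
\item[(iii)] $|\rho_g(w(u),v)-g(u,v)|\leq2^{-3s-5}$ for all $g$, $u$ and $v$.
\end{enumerate}
\end{lemma}

\begin{proof}
For input gates, (ii) and (iii) hold by definition, so let $g>n$.

\emph{The generating polynomial.} Cut $v$ into blocks $v^1,\dots,v^d$ of $b$ bits each. For $z\in\bits^b$, let $[v^j=z]$ be the product of $b$ factors of the form $v_i$ or $1-v_i$ that tests this equality. Take variables $X_{j,z}$ and $y_{n+1},\dots,y_s$, let $y_1,\dots,y_n$ stand for $(u,v)$, and put
\[
F_g(u,X)=\sum_{v,\,y_{n+1},\dots,y_s\text{ Boolean}}\ y_g\prod_{n<k\leq s}\big(1-(y_k+y_{k'}y_{k''}-1)^2\big)\prod_{j=1}^d\ \sum_{z\in\bits^b}[v^j=z]\,X_{j,z}.
\]
For Boolean $u$ and $v$, the first product is $1$ if the $y_k$ are the true gate values, and $0$ otherwise. Thus $F_g(u,X)=\sum_vg(u,v)\prod_jX_{j,v^j}$ for Boolean $u$.

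The summand has cost $2^{O(b)}$. Apply Lemma~\ref{lem:sum} with $p=3s+5$ and the same $t$ for all $g$. We obtain an exponent $e\leq2^{O(b)}$ and constant-free circuits $A_g(u,X)$ of cost at most $S=2^{O(b)}$ with $\|2^{-e}A_g-F_g\|\leq2^{-p}$. By repeatedly adding $0$ to the output, we may assume that each $A_g$ has exactly $S$ gates.

\emph{A normal form.} Fix a Boolean $u$ and substitute it into $A_g$. Let $h_{a,i}$ be the homogeneous component of degree $i$ in $X$ at gate $a$. We find integers $\alpha$ and $\beta$ such that
\begin{equation}\label{eq:normal}
h_{a,1}=\sum_{j,z}\alpha_{a,j,z}X_{j,z},\qquad
h_{a,i}=\sum_{k=1}^{i-1}\ \sum_{a_1,a_2\leq S}\beta_{a,i,k,a_1,a_2}\,h_{a_1,k}\,h_{a_2,i-k}\quad(2\leq i\leq d).
\end{equation}
Let $\mathbf c_{a,i}$ be the vector of these coefficients for $h_{a,i}$. We define it by recursion on $a$. At a leaf $X_{j,z}$, the vector $\mathbf c_{a,1}$ is a unit vector. All other vectors at leaves are zero. If $a=a_1\pm a_2$, let $\mathbf c_{a,i}=\mathbf c_{a_1,i}\pm\mathbf c_{a_2,i}$. If $a=a_1\times a_2$, let
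\[
\mathbf c_{a,i}=h_{a_1,0}\,\mathbf c_{a_2,i}+h_{a_2,0}\,\mathbf c_{a_1,i}+\mathbf d,
\]
where $\mathbf d$ has a $1$ in each position $(k,a_1,a_2)$ with $0<k<i$ and is zero elsewhere. Then \eqref{eq:normal} holds.

Since $|h_{a,0}|\leq\bar a$, induction shows that all entries of $\mathbf c_{a,i}$ have modulus at most $(2\fd(a)-1)\bar a$. Indeed, at a product gate the bound obtained is $(2\fd(a)-2)\bar a+1$. By \eqref{eq:norm}, all entries have modulus less than $2^L$, where $L=2S^2$. So the recursion computes them from $u$ in time $2^{O(b)}$.

\emph{The generic circuit.} Now read \eqref{eq:normal} as the definition of a circuit with output $h_{S,d}$, in which the $\alpha$ and $\beta$ are variables. Its gate for $h_{a,i}$ has syntactic degree $2i-1$ in these variables. Replace each $\alpha$ and $\beta$ by an expression $\sum_{k<L}2^k(x_k-x'_k)$, where the $x_k$ and $x'_k$ are fresh coordinates of $w$. Replace each $X_{j,z}$ by $[v^j=z]$. Call the result $R_g$. It has $2^{O(b)}$ gates, formal degree $O(db)$, and $\deg_wR_g\leq2d-1$.

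Let $\Gamma(u)$ output the binary expansions of the positive and negative parts of the coefficients computed above, for all $g$. Then (i) and (ii) hold, with a constant $c_1$ that does not depend on $\varphi$, $b$ or $d$.

Finally, $R_g(w(u),v)$ is the component of degree $d$ of $A_g(u,X)$, evaluated at the Boolean point $X_{j,z}=[v^j=z]$. The polynomial $F_g(u,X)$ is homogeneous of degree $d$ in $X$ and takes the value $g(u,v)$ at that point. So (iii) follows from $\|2^{-e}A_g-F_g\|\leq2^{-p}$.
\end{proof}

We shall twice need the following estimate. If $x,y\in\bits$ and $|\tilde x-x|,|\tilde y-y|\leq\xi\leq1$, then
\begin{equation}\label{eq:prod}
|\tilde x\tilde y-xy|\leq|\tilde x-x|\,|\tilde y|+x\,|\tilde y-y|\leq3\xi.
\end{equation}

\begin{lemma}[One round]\label{lem:step}
Suppose the permanent is easy. There are a constant $\delta\in(0,1)$ and an integer $c\geq2$ for which the following holds. Let $\varphi$ be a tautological circuit with $n$ inputs and at most $2^b$ gates, where $b$ is an integer with $\sqrt n\leq b\leq\delta n$. Then $\varphi$ has a valid certificate $\kappa$ of length at most $2^{cb}$ such that $\Red(\varphi,\kappa)$ has at most $(1-\delta)n$ inputs and at most $2^{cb}$ gates.
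\end{lemma}

\begin{proof}
Put $K=8c_1+2$, $\delta=1/(2K)$, $d=\lfloor n/(Kb)\rfloor$, $r=db$ and $D=8d$. Since $n/(Kb)\geq2$, we have $d\geq1$ and $\delta n\leq r\leq n/K$. Since $b^2\geq n$, we have $d\leq b$. Take $W$, $e$, $\Gamma$ and the $R_g$ from Lemma~\ref{lem:rep}. Then $E$ has cost $2^{O(b)}$ and $\deg_wE\leq D$.

Let $N_j(w,v_{\leq j})$ be the sum of $E(w,v)$ over Boolean $v_{j+1},\dots,v_r$. Choose $p$ with $2^{-p}=\eta/4$, so that $p\leq2^{O(b)}$. Apply Lemma~\ref{lem:sum} to each $N_j$ with this $p$, obtaining a common exponent $e'$. Truncate the resulting circuits to degree $D$ in $w$, and call them $M_j$. Each $N_j$ has degree at most $D$ in $w$, so truncation does not increase the error. Hence
\[
\|m_j-N_j\|\leq\eta/4 .
\]
The $N_j$ satisfy the sum-check relations exactly, so every defect has modulus at most $3\eta/4$ at Boolean points. This proves (C1).

For (C2), let $s$ be the number of gates of $\varphi$ and let $\xi=2^{-3s-5}$. We use Lemma~\ref{lem:rep}(iii), the estimate \eqref{eq:prod}, and the assumption that $\varphi$ is tautological. At any point $(w(u),v)$, each of the at most $s$ squared expressions in \eqref{eq:E} has modulus at most $4\xi$. Since $2^r\leq2^s$ and $s\leq2^s$,
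\[
N_0(w(u))\leq2^r\cdot s\cdot16\xi^2\lambda^4\leq2^{-4s-6}\lambda^4=\lambda^4\eps^2/4 .
\]
As $\eta\leq\eps^2$ and $\lambda\geq1$, it follows that $m_0(w(u))\leq\lambda^4\eps^2/2$.

It remains to count. We have $\ell\leq c_1b$, and so
\[
r+D\ell\leq(1+8c_1)r=(K-1)r\leq n-r .
\]
Thus $\Red(\varphi,\kappa)$ has $n-r\leq(1-\delta)n$ inputs. Finally, $2^D\leq2^{8b}$, and all other parts of $\kappa$ have size and cost $2^{O(b)}$. So $\kappa$ and $\Red(\varphi,\kappa)$ have size $2^{O(b)}$.
\end{proof}

\begin{lemma}\label{lem:short}
If the permanent is easy, then there is a $\gamma<1$ such that every tautological circuit with $n$ inputs and $s$ gates has an $\ISC$ proof of length $s^{O(1+(n/\log s)^{\gamma})}$.
\end{lemma}

\begin{proof}
Let $\varphi_0$ be the circuit. Put $b=\lceil\max\{\log s,\sqrt n\}\rceil$ and $b_i=c^ib$. Suppose we have built a tautological circuit $\varphi_i$ with $n_i\leq(1-\delta)^in$ inputs and at most $2^{b_i}$ gates. Note that $\sqrt{n_i}\leq b_i$. If $b_i\leq\delta n_i$, then Lemma~\ref{lem:step} provides $\kappa_{i+1}$ and $\varphi_{i+1}$ with the same properties.

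Stop at the first $k$ with $b_k>\delta n_k$. Then $2^{n_k}\leq2^{b_k/\delta}$, so we have an $\ISC$ proof of length $2^{O(b_k)}$.

If $k\geq1$, then $c^{k-1}b\leq(1-\delta)^{k-1}n$. Define
\[
\beta=\frac{\log c}{\log c+\log\frac1{1-\delta}}<1 .
\]
Then $c^{k-1}\leq(n/b)^{\beta}$. So in every case $b_k=O\big(b+b\,(n/b)^{\beta}\big)$.

Put $\gamma=(1+\beta)/2$. If $\log s\geq\sqrt n$, then $b_k=O\big(\log s\cdot(1+(n/\log s)^{\gamma})\big)$, because $x^{\beta}\leq1+x^{\gamma}$ for all $x\geq0$. Otherwise $b=\Theta(\sqrt n)$ and $b_k=O(n^{\gamma})$, and $n^{\gamma}\leq\log s\cdot(n/\log s)^{\gamma}$.
\end{proof}

We turn to soundness, where no hypothesis on the permanent is made. The main point is to pass from sparse vectors $w$ to all Boolean vectors. For a set $J$ of positions, let $w^J$ be $w$ with the coordinates in $J$ set to $0$.

\begin{lemma}\label{lem:diff}
$\SOT$ proves the following. Let $P(w,v)$ be a constant-free circuit with $\deg_wP\leq D$, where $2^D$ and the cost of $P$ are bounded by a number given in unary. Let $w$ and $v$ be Boolean, and let $I$ be a set of $D+1$ positions of $w$. Then
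\[
\sum_{J\subseteq I}(-1)^{|J|}P(w^J,v)=0 .
\]
\end{lemma}

\begin{proof}
For a gate $a$ and $J\subseteq I$, let $a(J)$ be the value of $a$ at $(w^J,v)$. For $K\subseteq I$, put
\[
\hat a(K)=\sum_{J\subseteq K}(-1)^{|K\setminus J|}a(J).
\]
These sums, and all those below, have $2^{O(D)}$ terms, so they can be manipulated in $\SOT$.

If $A\subsetneq B\subseteq I$, then $\sum_{A\subseteq J\subseteq B}(-1)^{|J|}=0$, as one sees by toggling a fixed element of $B\setminus A$. Exchanging the order of summation therefore gives $a(J)=\sum_{K\subseteq J}\hat a(K)$. For a product gate $a=a_1\times a_2$, a second exchange gives
\[
\hat a(K)=\sum_{J\subseteq K}(-1)^{|K\setminus J|}\sum_{K_1,K_2\subseteq J}\hat a_1(K_1)\,\hat a_2(K_2)=\sum_{K_1\cup K_2=K}\hat a_1(K_1)\,\hat a_2(K_2).
\]

We show by induction on $a$ that $\hat a(K)=0$ whenever $|K|>\deg_wa$. This is a polynomial-time property of $a$. At a leaf outside $w$, the value $a(J)$ does not depend on $J$. At a leaf $w_i$, it depends only on whether $i\in J$. In both cases $K$ has an element on which $a(J)$ does not depend, and the terms of $\hat a(K)$ cancel in pairs. Sums and differences follow by linearity. At a product, $K_1\cup K_2=K$ forces $|K_1|>\deg_wa_1$ or $|K_2|>\deg_wa_2$, so every term vanishes.

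The lemma is the case of the output gate and $K=I$.
\end{proof}

\begin{proposition}[Soundness of $\ISC$ in $\SOT$]\label{prop:sound}
$\SOT$ proves that every circuit, and hence every formula, with an $\ISC$ proof is tautological.
\end{proposition}

\begin{proof}
We argue in $\SOT$. Let $\kappa$ be a valid certificate for $\varphi$. We show that $\varphi$ is tautological.

\emph{The defects are small everywhere.} We prove by $\Pi^b_1$ induction on $k\leq W$ that
\[
|\Delta_j(w,v)|\leq2^{(D+1)k}\eta
\]
for all $j$, all Boolean $v$, and all Boolean $w$ of weight at most $k$. For $k\leq D$ this follows from (C1). Suppose $w$ has weight $k>D$, and let $I$ consist of $D+1$ positions where $w$ is $1$. The defect $\Delta_j(\cdot,v)$ is a linear combination of values of circuits with $\deg_w\leq D$. By Lemma~\ref{lem:diff},
\[
\Delta_j(w,v)=-\sum_{\emptyset\neq J\subseteq I}(-1)^{|J|}\Delta_j(w^J,v).
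\]
There are fewer than $2^{D+1}$ terms, and each $w^J$ has weight less than $k$. This completes the induction. So all defects at Boolean points have modulus at most $\eta'=2^{(D+1)W}\eta=2^{-r-2}\eps^2$.

\emph{The reported sum dominates each summand.} Fix $u$ and let $w=w(u)$. We prove by $\Pi^b_1$ induction on $r-j$ that, for all Boolean $v$,
\[
m_j(w,v_{\leq j})\geq E(w,v)-(2^{r-j+1}-1)\eta'.
\]
For $j=r$ this is the bound on $\Delta_r$. For $j<r$, let $v'$ be $v$ with bit $j+1$ flipped. The bound on $\Delta_j$ and the induction hypothesis for $v$ and $v'$ give
\[
m_j(w,v_{\leq j})\geq E(w,v)+E(w,v')-2(2^{r-j}-1)\eta'-\eta'.
\]
Since $E(w,v')$ is a sum of squares, the claim follows. Taking $j=0$ and using (C2), we get for every $v$ that
\[
E(w,v)\leq\lambda^4\eps^2/2+2^{r+1}\eta'\leq\lambda^4\eps^2 .
\]

\emph{The circuit accepts.} Fix $v$. By the last inequality, each squared expression in \eqref{eq:E} has modulus at most $\eps$ at $(w,v)$. We prove by induction on $g$ that
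\[
|\rho_g(w,v)-g(u,v)|\leq4^g\eps,
\]
noting that $4^g\eps\leq1/4$. At input gates the difference is $0$, since $w$ begins with $u$. At any other gate, \eqref{eq:prod} bounds it by $\eps+3\cdot4^{g-1}\eps\leq4^g\eps$. As $|\rho_s(w,v)-1|\leq\eps$, the output $\varphi(u,v)$ is at distance less than $1$ from $1$. Hence $\varphi(u,v)=1$.

We have shown that $\varphi$ is tautological whenever $\Red(\varphi,\kappa)$ is. In an $\ISC$ proof, the last circuit $\varphi_k$ is tautological by direct evaluation. Being tautological is a $\Pi^b_1$ property, so induction on $i$ shows that every $\varphi_{k-i}$ is tautological. In particular $\varphi_0$ is.
\end{proof}

The results stated in the introduction now follow.

\begin{theorem}[Main theorem, restated]\label{thm:main}
Suppose the permanent has bounded circuits of polynomial cost. Then there are constants $\gamma<1$ and $C$ such that every tautology of size at most $s$ in at most $n$ variables, with $s\geq2$, has an $\EF$ proof of size at most
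\[
s^C\cdot2^{C\,n^{\gamma}(\log s)^{1-\gamma}}.
\]
\end{theorem}

\begin{proof}
The translation of the tautology has $O(s)$ gates. By Lemma~\ref{lem:short}, it has an $\ISC$ proof whose length obeys a bound of this form. By Proposition~\ref{prop:sound} and Theorem~\ref{thm:cook}, $\EF$ simulates $\ISC$. The simulation is applied once, to the whole proof, so it changes only the constant $C$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:intro}]
Suppose the permanent is easy. By Theorem~\ref{thm:main}, the tautologies in (i) have proofs of size $2^{n^{\gamma+o(1)}}$. Those in (ii) have proofs of size $N^{C(1+k^{\gamma})}$, which is less than $N^{\alpha k}$ for large $k$. Either bound contradicts the corresponding assumption.
\end{proof}

\begin{corollary}\label{cor:winwin}
If the permanent is easy, then for some $\theta>0$ there is a language in $\cls{NE}\cap\cls{coNE}$ that requires Boolean circuits of size $n^{1+\theta}$ for all large $n$.
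\end{corollary}

\begin{proof}
Summing over gate values as in the definition of $F_g$ expresses the number of witnesses accepted by a Boolean circuit as a sum of the kind in Lemma~\ref{lem:sum}. Applying that lemma with $p=2$ and rounding gives $\#\cls{P}\subseteq\cls{FP}/\mathrm{poly}$. In particular, $\cls{NP}$ search problems have polynomial-size circuits.

Choose $\theta>0$ with $(1+\theta)\gamma<1$, where $\gamma$ is from Lemma~\ref{lem:short}. Circuits with $n$ inputs and at most $n^{1+\theta}$ gates have codes of length $l=O(n^{1+\theta}\log n)$. Say that a code \emph{produces} the string of values of its circuit on the first $l+1$ inputs. Let $y\in\bits^{l+1}$ be the lexicographically first string that no code produces. Define the language at length $n$ by the truth table $y0\cdots0$. It has no circuit of size $n^{1+\theta}$.

To compute $y$ nondeterministically, guess it together with a circuit $\Lambda$ of size $l^{O(1)}$. Also guess $\ISC$ proofs of two statements: no code produces $y$, and $\Lambda(y')$ is a code producing $y'$ for every $y'<y$. Only the correct $y$ satisfies both, and a suitable $\Lambda$ exists by the first paragraph. Each statement is a circuit of size $l^{O(1)}$ with at most $l+1$ inputs. By Lemma~\ref{lem:short}, the proofs have length $2^{O(l^{\gamma}\log l)}\leq2^n$ for large $n$. So the language and its complement are both in $\cls{NE}$.
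\end{proof}

\end{document}
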